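\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
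\DeclareMathOperator{\wt}{wt}

\title{Monge's problem for differential equations in many unknowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Monge's problem asks whether the general solution of an underdetermined system of differential equations can be expressed by arbitrary functions and finitely many of their derivatives. Gromov proved that this is possible for generic linear systems, while Hilbert showed that it can fail for a single quadratic equation. We solve the problem affirmatively for polynomial systems of any fixed order and degree, ordinary or partial, whose leading terms have large rank. This includes the general system in sufficiently many unknowns, and every ordinary differential equation in sufficiently many unknowns with non-singular leading form. The solution is given by differential polynomials, and in odd degree it can be taken to be real. We also extend the theorems of Brauer and Birch on forms in many variables to arbitrary homogeneous differential equations.
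\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A differential equation with several unknown functions can sometimes be solved without integration. For example, the solutions of $u_1'+xu_2'=f$ are $u_2=t'-f$, $u_1=t-xu_2$, where $t$ is an arbitrary function. The search for such formulas is known as Monge's problem; see \cite{Zervos} for its early history. Hilbert \cite{Hilbert} proved in 1912 that there is none for $u_1'=(u_2'')^2$, and Cartan \cite{Cartan} found a criterion for ordinary differential systems with one more unknown than equations. The linear case is well understood: Gromov \cite[\S 2.3.8]{Gromov} proved that a generic underdetermined linear differential operator has a right inverse that is again a differential operator. Various special non-linear systems have been treated in control theory, in connection with flatness \cite{FLMR,AP}. However, a generic non-linear system cannot be solved in this way, no matter how underdetermined it is. The reason is that the variety which it defines in the space of highest derivatives would have to be covered by lines \cite{Sluis,Rouchon}.

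This obstruction disappears for polynomial equations whose degree is small compared to the number of unknowns. One may therefore ask whether Gromov's theorem extends from degree one to every fixed degree, once there are enough unknowns. For algebraic equations, statements of this kind are classical. Brauer \cite{Brauer} and Birch \cite{Birch} showed that forms in many variables have rational zeros, and Morin \cite{Morin} showed that a general hypersurface of large dimension is unirational; see also \cite{PS,HMP}. In this paper we prove the corresponding statements for differential equations. As far as we know, these are the first positive results on Monge's problem for general equations of arbitrary degree and order.

\subsection{Statement of results}

Let $K$ be a field of characteristic zero with commuting derivations $\partial_1,\ldots,\partial_m$, where $m \ge 1$. \emph{We always assume that the derivations are linearly independent over $K$.} We write $K\{u\}$ for the ring of differential polynomials in $u=(u_1,\ldots,u_n)$. This is the polynomial ring in the symbols $\partial^\alpha u_i$, for $\alpha \in \N^m$, and \emph{degree} means total degree in these symbols. We let $J_k(n)$ be the affine space with coordinates $\partial^\alpha u_i$ for $|\alpha| \le k$. A vector $u \in K^n$ has a \emph{jet} $j_k(u)$, which is a $K$-point of $J_k(n)$.

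The arithmetic hypothesis that we need does not involve the derivations.

\begin{definition}[\cite{BDS,LS}]
The field $K$ is \emph{Brauer} if, for each $d \ge 1$, all diagonal forms of degree $d$ in sufficiently many variables have a non-trivial zero over $K$. It is \emph{Birch} if this holds for each odd $d$.
\end{definition}

Algebraically closed fields are Brauer, and so is $\bC(x_1,\ldots,x_m)$ by the Tsen--Lang theorem. The field $\R(x_1,\ldots,x_m)$ is Birch \cite[\S 6]{LS}. We call an integer $d \ge 1$ \emph{admissible} if $K$ is Brauer, or if $K$ is Birch and $d$ is odd.

Each constant below carries the number of the statement that asserts its existence. Constants may depend on the underlying field $K$, but never on $n$ or on the coefficients of the equations. Our first result needs no non-degeneracy hypothesis.

\begin{theorem} \label{codim}
Let $F_1,\ldots,F_R \in K\{u\}$ be homogeneous, of admissible degrees $\le d$ and of order $\le r$. For each $k \ge 0$, the Zariski closure of
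\[
\{ j_k(u) : u \in K^n,\ F_1(u)=\cdots=F_R(u)=0 \}
\]
has codimension at most $C_{\ref*{codim}}(m,r,d,R,k)$ in $J_k(n)$. In particular, there is a non-zero solution in $K^n$ when $n$ is sufficiently large.
\end{theorem}

Now fix $d \ge 2$ and $r \ge 1$, and let $F=(F_1,\ldots,F_R)$ be differential polynomials of degree $\le d$ and order $\le r$, not necessarily homogeneous. The degree $d$ part of $F_a$ has a unique expression
\begin{equation} \label{eq:T}
\sum_{\alpha} T_{a,\alpha}(\partial^{\alpha_1}u,\ldots,\partial^{\alpha_d}u).
\end{equation}
Here $\alpha=(\alpha_1,\ldots,\alpha_d)$ runs over ordered tuples of multi-indices with $|\alpha_j| \le r$, each $T_{a,\alpha}$ is a $d$-linear form on $K^n$, and $T_{a,\alpha}(w_1,\ldots,w_d)$ is unchanged when the $\alpha_j$ and the $w_j$ are permuted simultaneously. We call $\alpha$ \emph{leading} if $|\alpha_j|=r$ for all $j$.

\begin{definition}
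The \emph{leading rank} $\rho(F)$ is the minimum codimension in $(\ol{K}{}^n)^{d-1}$ of
\[
\Big\{ (w_2,\ldots,w_d) : \sum_{a,\alpha} b_{a,\alpha} T_{a,\alpha}(-,w_2,\ldots,w_d)=0 \Big\}.
\]
The minimum is over all non-zero families $(b_{a,\alpha})$ of elements of $\ol{K}$, indexed by $1 \le a \le R$ and leading $\alpha$.
\end{definition}

The codimension in this definition is the geometric rank of \cite{KMZ}. A single ordinary differential equation whose degree $d$ form in $u^{(r)}$ is non-singular has leading rank $n$, and the leading rank of a general system tends to infinity with $n$; see \S \ref{s:examples}. Our main result is the following.

\begin{theorem} \label{main}
Suppose that $d$ is admissible and $\rho(F) \ge C_{\ref*{main}}(m,r,d,R)$. Then there is a vector of differential polynomials $\Phi \in K\{f_1,\ldots,f_R,t_1,\ldots,t_p\}^n$, for some $p$, with the following properties.
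\begin{enumerate}
\item We have $F(\Phi(f,t))=f$ identically.
\item Let $K'/K$ be an extension of differential fields, and let $f \in (K')^R$. If $g \in K'\{u\}$ satisfies $g(\Phi(f,t))=0$ identically in $t$, then $g$ vanishes on every solution $u \in (K')^n$ of $F(u)=f$.
\end{enumerate}
\end{theorem}

Part (a) gives a right inverse of $F$ that is a polynomial differential operator. Part (b) says that $\Phi$ is the general solution: its values are dense, in the Kolchin topology, in the set of all solutions. Nothing is assumed about the non-leading terms of $F$.

We record two consequences.

\begin{corollary} \label{cor:prime}
In the situation of Theorem~\ref{main}, the radical differential ideal generated by $F_1,\ldots,F_R$ is prime. It consists of the differential polynomials that vanish on all solutions in $K^n$.
\end{corollary}

\begin{proof}
A radical differential ideal is an intersection of prime differential ideals, so it is the ideal of its solutions in all extension fields. By the theorem, this is the kernel of the homomorphism $g \mapsto g(\Phi(0,t))$, which is prime. If $g$ vanishes on all solutions in $K^n$, then $g(\Phi(0,t))$ vanishes on $K^p$, and so it is zero by Lemma~\ref{lem:dense}.
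\end{proof}

\begin{corollary}
Suppose that $F$ has coefficients in $\R[x_1,\ldots,x_m]$, that $d$ is odd, and that $\rho(F)$ is sufficiently large. Then there is a non-zero polynomial $h$ such that $F \colon C^\infty(\Omega)^n \to C^\infty(\Omega)^R$ is surjective for every open set $\Omega \subset \R^m$ on which $h$ has no zero.
\end{corollary}

\begin{proof}
Apply the theorem over $\R(x_1,\ldots,x_m)$, and let $h$ be a common denominator of the coefficients of $\Phi$.
\end{proof}

\begin{remark}
We do not claim that every solution is a value of $\Phi$, nor that $t$ can be recovered from $u$, as flatness would require. We have also made no attempt to optimize the constants.
\end{remark}

\subsection{Comments on the proofs}

Both proofs use substitutions $\lambda=s_1v_1+\cdots+s_Nv_N$, where the $v_i$ are vectors in $K^n$ and the $s_i$ are new unknown functions. For Theorem~\ref{codim}, we choose the $v_i$ so that no derivative of the $s_i$ appears in $F(\lambda)$. This is again a system of differential equations, but its monomials contain fewer derivatives than those of $F$, since at least one derivative has fallen on the $s_i$. As in \cite{Birch,LS}, we solve for all the $v_i$ simultaneously, which keeps the degrees odd. An induction then reduces the theorem to the case of algebraic equations, which is due to Bik, Draisma, and Snowden \cite{BDS} over Brauer fields and to Lampert and Snowden \cite{LS} over Birch fields.

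For Theorem~\ref{main}, we follow the plan of Morin's construction, and lower the degree by passing to a linear subspace. If the degree $d$ part of $F$ vanishes on $\lambda$, then $F(z+\lambda)$ has degree $d-1$ in $s$, and its top coefficients are affine linear in $z$. We want to prescribe these coefficients. In Morin's setting this is linear algebra. Here it is a system of linear differential equations, and we are not allowed to integrate.

Gromov's theorem does not apply to this system, because the $v_i$ satisfy non-linear equations and so the system is not generic. We do use his method of passing to the adjoint operator. We show that the jets of $(v_1,\ldots,v_N)$ for which there is no right inverse lie in a set whose codimension grows with $\rho(F)$. By Theorem~\ref{codim}, the jets available to us fill a set of bounded codimension, so a good choice exists.

\subsection{Outline}

In \S \ref{s:prelim}, we collect some facts from differential algebra. Theorem~\ref{codim} is proved in \S \ref{s:homog}, and is used in \S \ref{s:frames} to find the vectors $v_i$. In \S \ref{s:universal}, we solve systems whose top coefficients we are free to choose. The proof of Theorem~\ref{main} is completed in \S \ref{s:end}, and \S \ref{s:examples} contains examples.

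\section{Preliminaries on differential polynomials} \label{s:prelim}

The facts in this section are standard, but we include their short proofs. A general reference is \cite{Kolchin}.

\subsection{Definitions}

The \emph{weight} of a monomial $\mu=\prod_j \partial^{\alpha_j}u_{i_j}$ is $\wt(\mu)=\sum_j |\alpha_j|$. The weight of a differential polynomial is the largest weight of its monomials. We write $[\,\cdots]$ for the differential ideal generated by a list of elements. Dimensions of constructible sets are computed over an algebraic closure, and the codimension of such a set is that of its largest component.

\begin{lemma} \label{lem:dense}
An element of $K\{u\}$ that vanishes on $K^n$ is zero.
\end{lemma}

\begin{proof}
Choose $x_1,\ldots,x_m \in K$ with $\det(\partial_ix_j) \ne 0$. Taylor expansion identifies $j_k$ with a ring homomorphism $K \to K[X_1,\ldots,X_m]/(X_1,\ldots,X_m)^{k+1}$. The images of the $x_j$ generate the target as a $K$-algebra. Thus $j_k(K^n)$ is a $\Q$-subspace that spans $J_k(n)$ over $K$, and such a subspace is Zariski dense.
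\end{proof}

The same elements $x_j$ show that the derivations remain independent in every differential extension of $K$.

\subsection{Dominant maps}

A tuple $\phi \in \Q\{t_1,\ldots,t_p\}^M$ will be called a \emph{map}. It is \emph{dominant} if the homomorphism $\Q\{y_1,\ldots,y_M\} \to \Q\{t\}$ given by $y \mapsto \phi$ is injective. Compositions of dominant maps are dominant, and so is the product of a dominant map with an identity map.

\begin{lemma} \label{lem:linear}
Let $t_0 \in \Q^p$, and let $\ell(t)$ be the linear part of $\phi(t_0+t)$. If $\ell$ has a right inverse that is a linear differential operator over $\Q$, then $\phi$ is dominant.
\end{lemma}

\begin{proof}
Suppose $g(\phi)=0$ with $g \ne 0$, and let $g_0$ be the non-zero homogeneous part of $g(\phi(t_0)+y)$ of least degree. Then $g_0(\ell)=0$. Composing with the right inverse gives $g_0=0$, a contradiction.
\end{proof}

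\subsection{Flat homomorphisms}

Put $\gamma=(r,0,\ldots,0)$, so that $\partial^\gamma=\partial_1^r$.

\begin{lemma} \label{lem:flat}
Let $E_1,\ldots,E_M \in K\{z_1,\ldots,z_n\}$ have order $\le r$, and let $h$ be an $M \times M$ minor of the matrix $\big(\partial E_b/\partial(\partial^\gamma z_i)\big)$. Then the homomorphism $K\{y_1,\ldots,y_M\} \to K\{z\}[1/h]$ given by $y \mapsto E$ is flat.
\end{lemma}

\begin{proof}
A filtered colimit of flat ring homomorphisms is flat. It therefore suffices to show that the induced morphism $J_{r+k}(n) \to J_k(M)$ is smooth at each geometric point where $h \ne 0$. Suppose that at such a point there is a non-trivial linear relation $\sum p_{b,\beta}\, d(\partial^\beta E_b)=0$ between the differentials. Let $l$ be the largest value of $|\beta|$ that occurs, and put
\[
p_b(\xi)=\sum_{|\beta|=l} p_{b,\beta}\xi^\beta, \qquad
\sigma_{b,i}(\xi)=\sum_{|\alpha|=r} \frac{\partial E_b}{\partial(\partial^\alpha z_i)}\,\xi^\alpha .
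\]
The components of the relation along the coordinates of order $r+l$ give $\sum_b p_b(\xi)\sigma_{b,i}(\xi)=0$ for all $i$. But $\sigma(\xi)$ has rank $M$ at $\xi=(1,0,\ldots,0)$, and hence for general $\xi$. So all $p_b$ vanish, a contradiction.
\end{proof}

\subsection{Right inverses}

Let $D=K[\partial_1,\ldots,\partial_m]$ be the ring of linear differential operators. An $M \times n$ matrix $L=\sum_\alpha A_\alpha\partial^\alpha$ over $D$ has the adjoint $L^*c=\sum_\alpha (-\partial)^\alpha(A_\alpha^{\mathsf{T}}c)$. Taking adjoints is an involution that reverses products.

\begin{lemma} \label{lem:adjoint}
Suppose that $L^*c=0$ has no non-zero solution in any differential field extension of $K$. Then $LL'=1$ for some $n \times M$ matrix $L'$ over $D$.
\end{lemma}

\begin{proof}
Let $P$ be the quotient of the left module $D^M$ by the submodule generated by the rows of $L^*$. The images of the basis vectors generate $P$ and form a solution of $L^*c=0$. The fraction field of the symmetric algebra $\operatorname{Sym}_K(P)$ is a differential field containing $P$, so the hypothesis gives $P=0$. Thus $L^*$ has a left inverse, and we let $L'$ be the adjoint of that inverse.
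\end{proof}

\section{Homogeneous systems} \label{s:homog}

In this section we prove Theorem~\ref{codim}. We use the following result, from \cite{BDS} in the Brauer case and \cite[Theorem~1.3]{LS} in the Birch case.

\begin{theorem} \label{algebraic}
Consider $R$ ordinary forms over $K$ in $n$ variables, of admissible degrees $\le d$. The Zariski closure of the set of their common zeros in $K^n$ has codimension at most $C_{\ref*{algebraic}}(d,R)$ in $\A^n$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{codim}]
\textit{The case $k=0$.} Fix $m$, $r$, and $d$. We prove the statement for all $R$ and all systems of weight $\le w$, by induction on $w$. This suffices, since the weight is at most $dr$. The case $w=0$ is Theorem~\ref{algebraic}.

Let $w>0$ and put $N=C_{\ref*{algebraic}}(d,R)+1$. For $v=(v_1,\ldots,v_N) \in (K^n)^N$, expand
\begin{equation} \label{eq:expand}
F_a(s_1v_1+\cdots+s_Nv_N)=\sum_\mu E_{a,\mu}(v)\,\mu,
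\end{equation}
where $\mu$ runs over monomials in the derivatives of the $s_i$. The differential polynomial $E_{a,\mu}$ is homogeneous of the same degree as $F_a$, has order $\le r$, and has weight $\le w-\wt(\mu)$. The number of pairs $(a,\mu)$ is bounded independently of $n$.

Let $U \subset K^{nN}$ be the set of $v$ such that $E_{a,\mu}(v)=0$ whenever $\wt(\mu)>0$. By induction, its closure has codimension at most some constant $C$. For $v \in U$, the right sides of \eqref{eq:expand} are ordinary forms in $s_1,\ldots,s_N$. By the choice of $N$, they have a common non-trivial zero in $K^N$.

Let $Y \subset \A^n$ be the closure of the set of solutions of $F=0$. We have shown that $U$ lies in the projection of
\[
\{ (s,v) \in (\A^N \setminus 0) \times \A^{nN} : s_1v_1+\cdots+s_Nv_N \in Y \}.
\]
This variety has dimension $N+nN-\codim Y$. Hence $\codim Y \le C+N$.

\textit{The general case.} Now use vectors $v_\beta$ and unknowns $s_\beta$ indexed by the multi-indices with $|\beta| \le k$. We regard $v=(v_\beta)$ as a point of $J_k(n)$. Let $U$ be the set of $v$ for which all the coefficients in \eqref{eq:expand} vanish. By the first case, the closure of $U$ has bounded codimension.

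Let $I$ be the ideal of polynomials on $J_k(n)$ that vanish on the jets of all solutions. For $g \in I$ and $v \in U$, the differential polynomial $g(j_k(\sum_\beta s_\beta v_\beta))$ vanishes for all values of the $s_\beta$ in $K$. By Lemma~\ref{lem:dense}, it is zero as a polynomial in the symbols $\partial^\alpha s_\beta$. Substitute $X^{|\beta|}$ for $\partial^\beta s_\beta$, where $X$ is a variable, and $0$ for all other symbols. Then $\partial^\alpha(\sum_\beta s_\beta v_\beta)$ becomes $X^{|\alpha|}v_\alpha$ plus terms of lower degree in $X$. It follows that the part of $g$ of highest weight vanishes at $v$.

Thus $U$ lies in the zero locus of the initial ideal of $I$ with respect to weight. That locus is a flat degeneration of $V(I)$, so its dimension is at most that of $V(I)$. Hence $\codim V(I)$ is bounded.
\end{proof}

\begin{remark} \label{rmk:uniform}
If $K$ is algebraically closed, we can take $C_{\ref*{algebraic}}(d,R)=R$. The proof then gives a constant $C_{\ref*{codim}}$ that is valid for all algebraically closed $K$ at once.
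\end{remark}

\section{Isotropic frames} \label{s:frames}

\subsection{Set-up} \label{ss:setup}

Let $F$ have degree $\le d$ and order $\le r$, and write $\rho=\rho(F)$. Fix $N$, and let $\cM_e$ be the set of monomials of degree $e$ and order $\le r$ in $s=(s_1,\ldots,s_N)$. A \emph{frame} is a tuple $v \in (K^n)^N$. Put $\lambda=\sum_i s_iv_i$, so that
\begin{equation} \label{eq:leibniz}
\partial^\alpha\lambda=\sum_i \sum_{\beta \le \alpha} \binom{\alpha}{\beta}\,\partial^{\alpha-\beta}s_i \cdot \partial^\beta v_i .
\end{equation}
For a vector $z$ of $n$ differential indeterminates, write
\begin{equation} \label{eq:taylor}
F_a(z+\lambda)=\sum_{e=0}^d \sum_{\mu \in \cM_e} E_{a,\mu}(z,v)\,\mu .
\end{equation}

The coefficients with $\mu \in \cM_d$ do not involve $z$. We call $v$ \emph{isotropic} if they all vanish. The coefficients with $\mu \in \cM_{d-1}$ are affine linear in $z$, and we denote their linear part by $L_v$. This is a matrix over $D$ with $M_1=R\,|\cM_{d-1}|$ rows and $n$ columns. Finally, let $M$ be the number of pairs $(a,\mu)$ with $\deg\mu<d$, and let $S_v \subset J_r(n)$ be the closed set where the $M \times n$ matrix
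\begin{equation} \label{eq:matrix}
\big( \partial E_{a,\mu}/\partial(\partial^\gamma z_i) \big)_{\deg\mu<d}
\end{equation}
has rank less than $M$.

The goal of this section is the following result.

\begin{proposition} \label{prop:frame}
Let $\kappa \ge 0$. Suppose that $d$ is admissible and $\rho \ge C_{\ref*{prop:frame}}(m,r,d,R,N,\kappa)$. Then there is an isotropic frame $v$ such that $L_v$ has a right inverse over $D$ and $\codim S_v>\kappa$.
\end{proposition}

\subsection{Extracting the leading terms}

The first lemma is a geometric form of Weyl differencing.

\begin{lemma} \label{lem:polar}
Let $g \colon \A^p \to \A^n$ be a polynomial map over $\ol{K}$ of degree $\le d-1$, and let $\tilde{g}$ be the symmetric multilinear map attached to its part of degree $d-1$. Suppose there are linear maps $\ep_2,\ldots,\ep_d \colon \A^n \to \A^p$ such that
\[
\tilde{g}(\ep_2w_2,\ldots,\ep_dw_d)=\sum_{a}\sum_{\alpha\ \mathrm{leading}} b_{a,\alpha}T_{a,\alpha}(-,w_2,\ldots,w_d),
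\]
with the $b_{a,\alpha}$ not all zero. Then $g^{-1}(0)$ is empty or has codimension at least $2^{1-d}\rho$.
\end{lemma}

\begin{proof}
Let $Y$ be the zero locus of the part of $g$ of degree $d-1$. The points at infinity of $g^{-1}(0)$ lie in $\bP(Y)$, so $\dim g^{-1}(0) \le \dim Y$.

Let $W$ be the set of $(w_2,\ldots,w_d)$ such that $\sum_{j \in I}\ep_jw_j \in Y$ for every non-empty subset $I$ of $\{2,\ldots,d\}$. It is the preimage of a product of $2^{d-1}-1$ copies of $Y$ under a linear map. Every component of this product contains the origin, so $\codim W \le 2^{d-1}\codim Y$. By the polarization identity, $\tilde{g}(\ep_2w_2,\ldots,\ep_dw_d)$ vanishes on $W$. Hence $\codim W \ge \rho$.
\end{proof}

We will apply this on jet spaces of $z$ and $v$. The coordinates of these spaces are grouped into \emph{blocks} $\partial^\beta z$ and $\partial^\beta v_i$, each of size $n$, and each $\ep_j$ will be the inclusion of a block. The next lemma tells us which blocks to use.

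Given scalars $c=(c_{a,\mu})$, let $c_a$ be the linear functional on polynomials in the $\partial^\alpha s_i$ with $c_a(\mu)=c_{a,\mu}$. We take it to be zero on monomials for which no scalar is given. For $0 \le e<d$, indices $i_2,\ldots,i_{e+1}$, and multi-indices $\beta=(\beta_2,\ldots,\beta_{e+1})$, put
\begin{equation} \label{eq:b}
b_{a,\alpha}(\beta)=\prod_{j=2}^{e+1}\binom{\alpha_j}{\beta_j} \cdot c_a\Big( \prod_{j=2}^{e+1}\partial^{\alpha_j-\beta_j}s_{i_j} \Big).
\end{equation}
This is understood to be zero unless $\beta_j \le \alpha_j$ for all these $j$. We write $|\beta|=\sum_j|\beta_j|$.

\begin{lemma} \label{lem:blocks}
Suppose that $c_{a,\mu} \ne 0$ for some $a$ and some $\mu \in \cM_e$, and let $\omega$ be the least weight of such a $\mu$. We can choose the $i_j$ and $\beta$, with $|\beta|=er-\omega$, so that:
\begin{enumerate}
\item $b_{a,\alpha}(\beta) \ne 0$ for some $a$ and some $\alpha_2,\ldots,\alpha_{e+1}$ with $|\alpha_j|=r$;
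\item $b_{a,\alpha}(\beta)=0$ whenever $|\alpha_j|<r$ for some $2 \le j \le e+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write such a monomial of weight $\omega$ as $\prod_{j=2}^{e+1}\partial^{\phi_j}s_{i_j}$, and put $\beta_j=(r-|\phi_j|,0,\ldots,0)$. Then (a) holds with $\alpha_j=\beta_j+\phi_j$. In the situation of (b), the monomial in \eqref{eq:b} has weight less than $er-|\beta|=\omega$.
\end{proof}

\subsection{Two dimension counts}

We now show that the conditions on $S_v$ and $L_v$ fail only in high codimension.

\begin{lemma} \label{lem:symbol}
There is a constructible set $B_1 \subset J_r(nN)$ of codimension at least $2^{1-d}\rho-M-\kappa$ such that $\codim S_v>\kappa$ whenever $j_r(v) \notin B_1$.
\end{lemma}

\begin{proof}
Fix a non-zero $c=(c_{a,\mu})_{\deg\mu<d} \in \ol{K}{}^M$. Let $g_c$ be the corresponding linear combination of the rows of \eqref{eq:matrix}, regarded as a polynomial map on $J_r(n) \times J_r(nN)$. It has degree $\le d-1$. By \eqref{eq:T}, its part of degree $d-1$ is
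\[
d\sum_a \sum_{\alpha:\ \alpha_1=\gamma} c_a\Big( T_{a,\alpha}\big(-,\partial^{\alpha_2}(z+\lambda),\ldots,\partial^{\alpha_d}(z+\lambda)\big) \Big).
\]
By the symmetry of the $T_{a,\alpha}$, we obtain $\tilde{g}_c$ by evaluating the $d-1$ arguments here at independent points.

Choose $e$ such that $c$ is non-zero on $\cM_e$, and choose $i_j$ and $\beta$ by Lemma~\ref{lem:blocks}. Let $\ep_j$ be the inclusion of the block $\partial^{\beta_j}v_{i_j}$ for $2 \le j \le e+1$, and of the block $\partial^\gamma z$ for $j>e+1$. By \eqref{eq:leibniz},
\[
\tilde{g}_c(\ep_2w_2,\ldots,\ep_dw_d)=d\sum_{a,\alpha} b_{a,\alpha}(\beta)\,T_{a,\alpha}(-,w_2,\ldots,w_d),
\]
where the sum is over those $\alpha$ with $\alpha_j=\gamma$ for $j=1$ and for $j>e+1$. By Lemma~\ref{lem:blocks}, only leading $\alpha$ contribute, and some coefficient is non-zero. Lemma~\ref{lem:polar} gives $\codim g_c^{-1}(0) \ge 2^{1-d}\rho$.

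Letting $c$ vary, we see that \eqref{eq:matrix} has rank less than $M$ on a closed subset of $J_r(n) \times J_r(nN)$ of codimension at least $2^{1-d}\rho-M$. Its fiber over $j_r(v)$ is $S_v$. Take $B_1$ to be the set of points of $J_r(nN)$ whose fiber has codimension $\le \kappa$.
\end{proof}

\begin{lemma} \label{lem:inverse}
There is a constructible set $B_2 \subset J_{2r}(nN)$ of codimension at least $2^{1-d}\rho-\dim J_r(M_1)$ such that $L_v$ has a right inverse over $D$ whenever $j_{2r}(v) \notin B_2$.
\end{lemma}

\begin{proof}
For $c=(c_{a,\mu})_{\mu \in \cM_{d-1}}$ with entries in a differential extension of $K$, we have
\begin{equation} \label{eq:adj}
L_v^*c=d\sum_{a,\alpha}(-\partial)^{\alpha_1}\Big( c_a\big( T_{a,\alpha}(-,\partial^{\alpha_2}\lambda,\ldots,\partial^{\alpha_d}\lambda) \big) \Big),
\end{equation}
where the outer derivatives act on each of the $n$ components. After expansion by the Leibniz rule, this is a polynomial over $K$ in $j_r(c)$ and $j_{2r}(v)$. It is homogeneous of degree $d-1$ in $j_{2r}(v)$.

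Say that a point of $J_r(M_1)$ has \emph{level} $\omega$ if all of its coordinates $\partial^\beta c_{a,\mu}$ with $\wt(\mu)<\omega$ vanish, while $c_{a,\mu} \ne 0$ for some $a$ and some $\mu$ of weight $\omega$. The points that have a level form a constructible set $\Gamma$. The jet of any non-zero vector $c$ over a differential field lies in $\Gamma$.

Fix a $\ol{K}$-point of level $\omega$, and let $g$ be the polynomial map on $J_{2r}(nN)$ obtained by inserting it in \eqref{eq:adj}. The terms coming from a given $\alpha$ and $\mu$ have weight at most $\sum_j|\alpha_j|-\wt(\mu)$ in $v$. So $g$ has weight at most $dr-\omega$. The terms of exactly this weight are those for which $\alpha$ is leading, $\wt(\mu)=\omega$, and all of $\partial^{\alpha_1}$ falls on $v$.

Choose $i_2,\ldots,i_d$ by Lemma~\ref{lem:blocks}, with $e=d-1$. Let $\xi_2,\ldots,\xi_d$ be $m$-tuples of variables. For leading $\alpha$, put
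\[
p_{a,\alpha}=(\xi_2+\cdots+\xi_d)^{\alpha_1} \sum_{|\beta|=(d-1)r-\omega} b_{a,\alpha}(\beta)\,\xi_2^{\beta_2}\cdots\xi_d^{\beta_d}.
\]
By Lemma~\ref{lem:blocks}(a), some $p_{a,\alpha}$ is a product of two non-zero polynomials. Let $\xi^\delta=\xi_2^{\delta_2}\cdots\xi_d^{\delta_d}$ be a monomial that occurs in it. Then $|\delta|=dr-\omega$ and $|\delta_j| \le 2r$. Let $\ep_j$ be the inclusion of the block $\partial^{\delta_j}v_{i_j}$. Only the terms of $g$ of weight $dr-\omega$ contribute to $\tilde{g}$ on these blocks, so \eqref{eq:leibniz} and the Leibniz rule give
\[
\tilde{g}(\ep_2w_2,\ldots,\ep_dw_d)=(-1)^rd\sum_a\sum_{\alpha\ \mathrm{leading}} \big(\text{coefficient of $\xi^\delta$ in $p_{a,\alpha}$}\big)\,T_{a,\alpha}(-,w_2,\ldots,w_d).
\]
By Lemma~\ref{lem:polar}, $\codim g^{-1}(0) \ge 2^{1-d}\rho$.

Let $B_2$ be the projection to $J_{2r}(nN)$ of the zero locus of \eqref{eq:adj} in $\Gamma \times J_{2r}(nN)$. It has the required codimension. If $j_{2r}(v) \notin B_2$, then the fiber of this locus over $j_{2r}(v)$ is empty over every extension field. Thus $L_v^*c=0$ has no non-zero solution, and Lemma~\ref{lem:adjoint} applies.
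\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frame}]
Isotropy is a system of $R\,|\cM_d|$ homogeneous differential equations of degree $d$ and order $\le r$ in $v \in K^{nN}$. By Theorem~\ref{codim}, the closure of the set of $2r$-jets of isotropic frames has codimension bounded independently of $n$ and $\rho$. If $\rho$ is large enough, then $B_2$ and the preimage of $B_1$ in $J_{2r}(nN)$ both have greater codimension. So the jet of some isotropic frame avoids both.
\end{proof}

\section{Universal solutions} \label{s:universal}

In this section we work over $\Q$. A \emph{system} in $N$ unknowns is an $R$-tuple of differential polynomials of order $\le r$. We identify a system with its tuple of coefficients, and treat these coefficients as differential indeterminates. Let $\cP_e(N)$ be the space of systems of degree $\le e$, and $\cH_e(N)$ the space of homogeneous systems of degree $e$. For a system $q$, we write $q^+$ for the system obtained by deleting its constant terms.

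The next result says that a system with suitably chosen top part can be solved, whatever its other terms are. Moreover, there are enough choices to reach a generic system together with a generic solution of it.

\begin{proposition} \label{prop:universal}
For each $e \ge 1$, there are an integer $N$, a map $H(t)$ with values in $\cH_e(N)$, and a map $\Psi(q,t)$ with $N$ components, where $q \in \cP_{e-1}(N)$, such that:
\begin{enumerate}
\item $\Psi(q,t)$ is a zero of the system $H(t)+q$, identically in $q$ and $t$;
\item the map $(q,t) \mapsto (H(t),q^+,\Psi(q,t))$ is dominant.
\end{enumerate}
\end{proposition}

Call this statement $\mathrm{B}(e)$. We prove it together with a variant in which the top part is fixed:
\begin{description}
\item[$\mathrm{A}(e)$] There are an integer $N$, a system $G \in \cH_e(N)$ with coefficients in $\Q$, and a map $\Psi(q,t)$, where $q \in \cP_{e-1}(N)$, such that $\Psi(q,t)$ is a zero of $G+q$ and $(q,t) \mapsto (q^+,\Psi(q,t))$ is dominant.
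\end{description}
The statement $\mathrm{A}(1)$ holds with $N=R$, $G_a=s_a$, and $\Psi=-q$. The proposition therefore follows from the next two lemmas.

\begin{lemma}
$\mathrm{A}(e)$ implies $\mathrm{B}(e)$.
\end{lemma}

\begin{proof}
Let $G$ and $\Psi(q,t')$ be as in $\mathrm{A}(e)$, in unknowns $s$. Adjoin an unknown $\tau_{a,\mu}$ for each $a$ and each monomial $\mu \in \cM_e$ in $s$. Given a matrix $A$ of differential indeterminates and a system $Q$ in $(s,\tau)$, put $Q^A(s,\tau)=Q(s,\tau+As)$. This operation preserves the bound on the order and respects the homogeneous parts. Its inverse is $Q \mapsto Q^{-A}$.

\textit{The construction.} The parameters are $t=(A,G_1,\tau_0,t')$. Here $G_1$ is a homogeneous system of degree $e$ all of whose monomials involve $\tau$, and $\tau_0$ is a value for $\tau$. Put $H=(G+G_1)^{-A}$.

Let $q$ be a system of degree $<e$ in $(s,\tau)$. Write $q^A=q_1+q_2$, where $q_2$ consists of the terms that involve $\tau$. Then
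\[
(H+q)(s,\tau_0+As)=G(s)+\hat{q}(s), \qquad \hat{q}(s)=q_1(s)+(G_1+q_2)(s,\tau_0),
\]
and $\hat{q}$ has degree $<e$ in $s$. So $s=\Psi(\hat{q},t')$ and $\tau=\tau_0+As$ give a zero of $H+q$.

\textit{Reduction of dominance to the top part.} The map in Proposition~\ref{prop:universal}(b) is the composition
\begin{align*}
(q,A,G_1,\tau_0,t') &\mapsto (\hat{q},q_2,A,G_1,\tau_0,t') \mapsto (\hat{q}^+,s,q_2,A,G_1,\tau_0) \\
&\mapsto (q^+,s,\tau,A,G_1) \mapsto (q^+,s,\tau,H).
\end{align*}
The first and third maps are invertible, and the second is dominant by $\mathrm{A}(e)$. It remains to show that $(A,G_1) \mapsto H$ is dominant.

\textit{The top part.} For each $\mu \in \cM_e$, choose a factorization $\mu=\partial^{\alpha_\mu}s_{i_\mu} \cdot \mu'$. Let $G^0$ be the system with components $G^0_a=\sum_\mu \partial^{\alpha_\mu}\tau_{a,\mu} \cdot \mu'$. We apply Lemma~\ref{lem:linear} at $(A,G_1)=(0,G^0)$. Since $H=G(s)+G_1(s,\tau-As)$, the linear part there is
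\[
(A,G_1) \mapsto G_1-G^0(s,As).
\]
The first term supplies the coefficients of all monomials that involve $\tau$. For the others, restrict to matrices $A$ with $(As)_{a,\mu}=y_{a,\mu}s_{i_\mu}$. Then
\[
G^0_a(s,As)=\sum_\mu \partial^{\alpha_\mu}(y_{a,\mu}s_{i_\mu}) \cdot \mu'.
\]
The summand for $\mu$ is $y_{a,\mu}\,\mu$ plus multiples of monomials of smaller weight. The operator sending $y$ to the coefficients of $G^0(s,As)$ is thus a unitriangular matrix over $\Q[\partial_1,\ldots,\partial_m]$, and so it is invertible. Hence the linear part has a right inverse.
\end{proof}

\begin{lemma}
$\mathrm{B}(e)$ implies $\mathrm{A}(e+1)$.
\end{lemma}

\begin{proof}
Let $H(t)$ and $\Psi(q,t)$ be as in $\mathrm{B}(e)$, in $N$ unknowns $s$. Adjoin an unknown $\nu_{a,\mu}$ for each $a$ and each $\mu \in \cM_e$, and put $G_a=\sum_\mu \nu_{a,\mu}\,\mu$. A value of $\nu$ can be regarded as an element of $\cH_e(N)$.

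Write a system of degree $\le e$ in $(s,\nu)$ as $q=q_0+q_1+q_2$, where $q_0 \in \cH_e(N)$, $q_1 \in \cP_{e-1}(N)$, and $q_2$ consists of the terms that involve $\nu$. Set $\nu=H(t)-q_0$. As a system in $s$, the sum $G+q$ then becomes $H(t)+\hat{q}$, where $\hat{q}(s)=q_1(s)+q_2(s,\nu)$ has degree $<e$. So $s=\Psi(\hat{q},t)$ gives a zero $(s,\nu)$ of $G+q$.

The map in $\mathrm{A}(e+1)$ is the composition
\[
(q_0,q_1,q_2,t) \mapsto (q_0,q_2,\hat{q},t) \mapsto (q_0,q_2,H(t),\hat{q}^+,s) \mapsto (q_0,q_1^+,q_2,s,\nu).
\]
The outer maps are invertible, and the middle one is dominant by $\mathrm{B}(e)$.
\end{proof}

\section{Finishing the proof} \label{s:end}

We now prove Theorem~\ref{main}. Let $N$, $H$, and $\Psi$ be given by Proposition~\ref{prop:universal} with $e=d-1$. Let $\kappa$ be the constant $C_{\ref*{codim}}(m,r,d,dR,r)$ for algebraically closed fields (Remark~\ref{rmk:uniform}). These data depend only on $m$, $r$, $d$, and $R$. If $\rho(F)$ is large enough, Proposition~\ref{prop:frame} gives an isotropic frame $v$ with $\codim S_v>\kappa$, together with a right inverse $L'$ of $L_v$.

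\subsection{The formula}

Since $v$ is isotropic, $F(z+\sum_is_iv_i)-f$ is a system of degree $\le d-1$ in $s$. Write it as $E^{\mathrm{top}}(z)+E^{\mathrm{low}}(f,z)$, where $E^{\mathrm{top}}$ is its part of degree $d-1$. Thus $E^{\mathrm{top}}(z)=E^{\mathrm{top}}(0)+L_vz$. Define
\[
z'=z+L'\big(H(t)-E^{\mathrm{top}}(z)\big), \qquad
\Phi(f,z,t)=z'+\sum_{i=1}^N \Psi_i\big(E^{\mathrm{low}}(f,z'),t\big)\,v_i .
\]
The parameters of the theorem are $z$ and $t$ together. We have $E^{\mathrm{top}}(z')=H(t)$, and so $F(\Phi)=f$ by Proposition~\ref{prop:universal}(a). This proves part (a) of the theorem.

The properties of $v$ and $L'$ persist over any differential extension $K'$, and we make no further use of the admissibility of $d$ over $K$. To prove (b), we may therefore replace $K$ by an algebraic closure of $K'$. Fix $f \in K^R$, a differential polynomial $g \in K\{u\}$ with $g(\Phi)=0$, and a solution $u \in K^n$ of $F(u)=f$. We must show that $g(u)=0$.

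\subsection{Non-degenerate solutions} \label{ss:nondeg}

Suppose first that $j_r(u) \notin S_v$. Choose an $M \times M$ minor $h$ of \eqref{eq:matrix} with $h(u) \ne 0$.

Let $Q$ be the system in $\cP_{d-1}(N)$ whose coefficients are differential indeterminates, and let $B=K\{Q\}$ be the differential polynomial ring on these coefficients. Write $Q=Q^{\mathrm{top}}+Q^{\mathrm{low}}$ as above. By Proposition~\ref{prop:universal}(a), there is a homomorphism of differential $B$-algebras
\[
B\{s\}/[Q(s)] \longrightarrow B\{t\}/[Q^{\mathrm{top}}-H(t)], \qquad s \mapsto \Psi(Q^{\mathrm{low}},t).
\]
Its source is $K\{Q^+,s\}$, since the relations just eliminate the constant terms of $Q$. Its target is $K\{Q^{\mathrm{low}},t\}$. So it is injective, by Proposition~\ref{prop:universal}(b).

The homomorphism $B \to K\{z\}[1/h]$ given by $Q \mapsto E^{\mathrm{top}}(z)+E^{\mathrm{low}}(f,z)$ is flat by Lemma~\ref{lem:flat}. Base change along it yields an injection
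\[
K\{z,s\}[1/h]\big/\big[F(z+\textstyle\sum_is_iv_i)-f\big] \longrightarrow K\{z,t\}[1/h]\big/\big[E^{\mathrm{top}}(z)-H(t)\big].
\]
In the ring on the right we have $z'=z$. The element $g(z+\sum_is_iv_i)$ therefore maps to $g(\Phi)=0$, and so it is zero in the ring on the left. That ring has a differential homomorphism to $K$ with $z \mapsto u$ and $s \mapsto 0$. Applying it gives $g(u)=0$.

\subsection{All solutions}

Now let $u$ be any solution. Write $F(u+y)-f=\sum_{e=1}^d P_e(y)$, where $P_e$ is homogeneous of degree $e$ in $y$. The conditions $P_1(y)=\cdots=P_d(y)=0$ are $dR$ homogeneous differential equations over the algebraically closed field $K$. By Theorem~\ref{codim}, the closure of the set of $r$-jets of their solutions has codimension at most $\kappa$. Since $\codim S_v>\kappa$, there is a solution $y$ with $j_r(u)+j_r(y) \notin S_v$.

For every $\ep \in \Q$ we have $F(u+\ep y)=f$, and for all but finitely many $\ep$ we have $j_r(u+\ep y) \notin S_v$. By \S \ref{ss:nondeg}, the polynomial $\ep \mapsto g(u+\ep y)$ has infinitely many zeros. It therefore vanishes at $\ep=0$. This completes the proof of Theorem~\ref{main}. \qed

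\section{Examples} \label{s:examples}

We first give a criterion for ordinary differential equations. When $m=1$, the leading terms of $F_a$ are $G_a(u^{(r)})$ for an ordinary form $G_a$ of degree $d$ in $n$ variables. We call $G_a$ the \emph{leading form} of $F_a$.

\begin{proposition} \label{prop:ode}
Let $m=1$. Suppose that the locus $\nabla G=0$ has codimension at least $\rho_0$ for every non-trivial $\ol{K}$-linear combination $G$ of the leading forms. Then $\rho(F) \ge \rho_0$.
\end{proposition}

\begin{proof}
There is only one leading $\alpha$, and $T_{a,\alpha}$ is the symmetric multilinear form attached to $G_a$. The cone in the definition of $\rho(F)$ meets the diagonal $w_2=\cdots=w_d$ in the locus $\nabla G=0$. The codimension of a cone is at least the codimension of its intersection with a linear subspace, taken inside that subspace.
\end{proof}

For example, Theorem~\ref{main} applies over $\bC(x)$, for $n$ large in terms of $d$ and $r$, to every equation
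\[
a_1\big(u_1^{(r)}\big)^d+\cdots+a_n\big(u_n^{(r)}\big)^d=P\big(u,u',\ldots,u^{(r)}\big).
\]
Here the $a_i$ are non-zero, and $P$ has total degree $\le d$ and degree $<d$ in $u^{(r)}$. It also applies to $u_1'=(u_2'')^d+\cdots+(u_n'')^d$, which is Hilbert's equation when $n=d=2$.

\begin{proposition} \label{prop:general}
If $n \ge C_{\ref*{prop:general}}(m,r,d,R) \cdot \rho_0$, then the systems with $\rho(F) \ge \rho_0$ form a non-empty Zariski open subset of the space of coefficients.
\end{proposition}

\begin{proof}
Dimension is upper semi-continuous in a family of cones, and $(b_{a,\alpha})$ ranges over a projective space. This gives openness.

For non-emptiness, take unknowns $u_{a,\alpha,j}$, for $1 \le a \le R$, leading $\alpha$, and $1 \le j \le d$, and put
\[
F_a=\sum_{\alpha\ \mathrm{leading}} \ \prod_{j=1}^d \partial^{\alpha_j}u_{a,\alpha,j}.
\]
On the basis vectors indexed by $(a,\alpha,1),\ldots,(a,\alpha,d)$, the form $T_{a',\alpha'}$ takes the value $1/d!$ if $(a',\alpha')=(a,\alpha)$, and $0$ otherwise. So these forms are linearly independent, and $\rho(F) \ge 1$. The sum of $\rho_0$ copies of $F$ in disjoint sets of unknowns has leading rank at least $\rho_0$. Adding unused unknowns does not change the leading rank.
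\end{proof}

\begin{remark}
Some hypothesis on the leading terms is needed in Theorem~\ref{main}: the equation $(u_1^2+\cdots+u_n^2)'=1/x$ has no solution over $\bC(x)$, for any $n$. Admissibility is needed as well, as $(u_1')^2+\cdots+(u_n')^2=-1$ shows over $\R(x)$.

The constant must also grow with the degree. Let $G$ be a non-singular complex form of degree $d$ in $n$ variables, with $3 \le n \le d$. If the conclusion of the theorem held for $G(u')=0$ over $\bC(x)$, then the derivative of $\Phi(0,t)$ would make the projective hypersurface $G=0$ unirational. This is impossible, because that hypersurface has a non-zero regular differential form of top degree.
\end{remark}

\begin{question}
We end with some questions that our method leaves open.
\begin{enumerate}
\item What is the true order of growth of $C_{\ref*{codim}}$ and $C_{\ref*{main}}$ when $K$ is algebraically closed?
\item Does Theorem~\ref{main} extend to systems that have degree $d$ in the highest derivatives, but larger bounded degree in the lower ones?
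\item For partial differential equations, can the hypothesis on the leading rank be weakened so as to allow leading terms such as $G(\partial_1u)+G(\partial_2u)$, with $G$ non-singular?
\end{enumerate}
\end{question}

\end{document}
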